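\documentclass[reqno,11pt]{amsart}
\usepackage{geometry,mathtools,amssymb,amsthm}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}{Remark}[section]
\newtheorem{example}{Example}
\newtheorem{Problem}{Problem}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\T}{\mathbb T}
\newcommand{\N}{\mathbb N}
\newcommand{\cA}{\mathcal A}
\newcommand{\cK}{\mathcal K}
\newcommand{\cM}{\mathcal M}
\newcommand{\cO}{\mathcal O}
\newcommand{\cX}{\mathcal X}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}

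\title[Cantor spectrum for quasi-periodic waveguides]{Cantor spectrum for typical analytic quasi-periodic waveguides}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every irrational $\alpha$ and every bounded connected cross-section $\Omega$, we prove that the Schr\"odinger operator $-\Delta+V(x,\theta+\alpha x,y)$ on $\R\times\Omega$ has Cantor spectrum for a residual and prevalent set of analytic potentials. The result holds at all energies and needs no smallness or arithmetic assumption. It settles the waveguide version of B.~Simon's problem on generic Cantor spectrum.
\end{abstract}
\maketitle

\section{Introduction}

A periodic medium has spectral bands, while a one-dimensional almost periodic medium tends to open gaps near every energy. In 1982 Simon \cite[Problem 6]{Si} asked for a proof that Cantor spectrum is generic for almost periodic Schr\"odinger operators in one dimension. We study this question for media that are infinite in one direction but have a genuine cross-section.

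\begin{example}[The lattice]
The operator $u_{n+1}+u_{n-1}+v(\theta+n\alpha)u_n$ on $\ell^2(\Z)$ is described by an $\mathrm{SL}(2,\R)$-cocycle over a rotation of $\T=\R/\Z$.
\end{example}

\begin{example}[The line]
For $V$ on $\T^2$, the operator $-\partial_x^2+V(x,\theta+\alpha x)$ is described by a cocycle of the same kind, namely the transfer matrix over a unit interval.
\end{example}

\begin{example}[Waveguides]
Let $\Omega\subset\R^d$ be bounded, open and connected. On $\cM=\R\times\Omega$, with Dirichlet boundary conditions, consider
\begin{equation}\label{H}
H_{V,\theta}=-\Delta+V(x,\theta+\alpha x,y),\qquad V\in C(\T^2\times\overline\Omega,\R).
\end{equation}
We allow $d=0$, which is the line. For $d\ge1$ there are infinitely many coupled transverse modes, and the number of propagating ones is unbounded as the energy grows.
\end{example}

What is known about Simon's problem depends on three features of the model.
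\begin{enumerate}
\item \textbf{Regularity.} Generic Cantor spectrum holds for limit-periodic potentials \cite{Mo,AS}, and for continuous $v$ on the lattice \cite{ABD}. On the line it holds for generic pairs of a frequency and a potential of low regularity \cite{FJP}. Eliasson \cite{El} treated generic analytic potentials at Diophantine frequencies in the perturbative regime.

\item \textbf{Frequencies.} For analytic $v$ on the lattice, the one-frequency problem has just been solved. The cosine was settled by Avila and Jitomirskaya \cite{AJ}. In the region of positive Lyapunov exponent, Goldstein and Schlag \cite{GS} proved Cantor spectrum for almost every $\alpha$, Han, Schlag and Yang \cite{HSY} for Diophantine $\alpha$, and Ge, Jitomirskaya and You \cite{GJY} for every irrational $\alpha$. Li, You and Zhou \cite{LYZ} then showed that, for each irrational $\alpha$, Cantor spectrum is generic and prevalent; see \cite{GP} for all frequencies and couplings at once. With two frequencies on the lattice the spectrum can be an interval \cite{GSV}.

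\item \textbf{Number of channels.} All these results concern scalar equations of second order in one variable. The arguments of \cite{GJY,LYZ} use almost reducibility, together with the scalar Wronskian or with $\mathrm{SL}(2,\R)$ normal forms. In a waveguide, a gap opens only if all propagating channels are reflected at the same energy.
\end{enumerate}

\subsection{Main results}
Throughout, $\alpha\in\R\setminus\Q$ is fixed. The spectrum of \eqref{H} is then independent of $\theta$, and we denote it by $\Sigma(V)$. A \emph{Cantor set} is a non-empty closed subset of $\R$, possibly unbounded, with no interior and no isolated point.

\begin{Problem}\label{prob}
Is $\Sigma(V)$ a Cantor set for a generic analytic $V$?
\end{Problem}

We answer this affirmatively. Analyticity is needed only in the second variable. For $\rho>0$, let $X_\rho$ be the Banach space of real functions
\[
V(\theta_1,\theta_2,y)=\sum_{k\in\Z}V_k(\theta_1,y)e^{2\pi ik\theta_2},\qquad V_k\in C(\T\times\overline\Omega),\qquad \sum_ke^{\rho|k|}\|V_k\|_\infty<\infty .
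\]

\begin{definition}
A subset of a Banach space is \textbf{thin} if it is covered by countably many closed sets $S_i$, where $S_i$ meets every line parallel to some vector $W_i\neq0$ in at most one point.
\end{definition}

A thin set is meagre. It is also shy in the sense of \cite{HSYo}, so its complement is prevalent.

\begin{theorem}\label{main}
Let $V_*\in X_\rho$, and let $U\subset\Omega$ be open and non-empty. Let $\cX$ be a separable Banach space, continuously embedded in $X_\rho$, whose closure contains all elements of $X_\rho$ supported in $\T^2\times U$. Then
\[
\{V\in\cX:\ \Sigma(V_*+V)\text{ is not a Cantor set}\}
\]
is thin in $\cX$.
\end{theorem}

In particular, the perturbation may be confined to an arbitrarily narrow tube inside the waveguide.

\begin{corollary}\label{cor}
Let $h>0$, and let $\mathcal B\subset\C^d$ be a closed ball, centred at $0$, that contains $\Omega$.
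\begin{enumerate}
\item Let $\cX$ consist of the continuous functions on $\{\theta\in\C^2/\Z^2:|\im\theta_i|\le h\}\times\mathcal B$ that are holomorphic in the interior and real at real points. Then $\Sigma(V)$ is a Cantor set for a residual and prevalent set of $V\in\cX$.
\item For $k=0,1,\dots,\infty$, the set $\Sigma(V)$ is nowhere dense for a dense $G_\delta$ set of real $V\in C^k(\T^2\times(\mathcal B\cap\R^d))$.
\end{enumerate}
\end{corollary}

\begin{remark}
Some exceptions are unavoidable, since $\Sigma(0)$ is a half-line. Our exceptional set depends on $\alpha$. We do not prove a statement for all irrational frequencies simultaneously, and we do not claim that every labelled gap is open.
\end{remark}

\subsection{Invertibility after complex deformation}
Since there is no finite transfer matrix, we need a form of Avila's global theory \cite{Av15} for operators of infinite range. The following statement may be useful elsewhere. Here $\cA_r$ is the algebra of analytic quasi-periodic matrices with exponentially decaying entries, $b^t$ is obtained from $b$ by an imaginary gauge field $t_1$ and an imaginary phase shift $t_2$, and $L$ is the logarithm of the Fuglede--Kadison determinant. Precise definitions are in Section~\ref{prelim}.

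\begin{theorem}\label{global}
Let $b\in\cA_r(\C^M)$ with $L(b)>-\infty$. Then $b^t$ is invertible for $t$ in an open set of full measure in $\{|t|<r\}$. Moreover, $t\mapsto L(b^t)$ is locally the maximum of finitely many affine functions with slopes in $\Z^2$.
\end{theorem}

For finite-dimensional cocycles, the corresponding result is due to Avila, Jitomirskaya and Sadel \cite{AJS}. We use their idea that subharmonicity gives estimates uniform in the phase at most complex heights.

\subsection{Difficulties and ideas of the proof}

\subsubsection{Detecting an interval.}
A Grushin reduction \cite{SZ} replaces $H-E$ by a matrix $a(E)\in\cA_r(\C^M)$. If $a(E)^t$ is invertible and $m$ is the slope of $L$ at $t$, convexity gives
\[
\Psi(E)=L(a(E))-L(a(E)^t)+\langle t,m\rangle\ge0 .
\]
Inside any interval of spectrum we find a subinterval on which $\Psi=0$, for some $t$ with $m\ne0$. This covers propagating and localized states at once. The potential then minimizes the energy average of $\Psi$, which is a smooth function of $V$. Regularizing a Lyapunov exponent by averaging is an idea that appears in \cite{Av11}.

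\subsubsection{Two variations.}
The vanishing of the first variation splits the density of states into two positive parts $P^+$ and $P^-$. This is a form of the reflectionless property of Kotani theory \cite{Ko,KS}, and the two parts correspond to the two oppositely monotone blocks in \cite{GJY}. The second variation measures scattering from $P^+$ to $P^-$.

We cannot locate an individual resonance between the two parts, because they need not be reducible. Instead we average the second variation over all harmonics in $\theta$. The result is the overlap of $P^+$ and $P^-$, as in the weak disorder formula for the Lyapunov exponent \cite{PF}. Unique continuation shows that this overlap is not zero.

\section{Preliminaries}\label{prelim}

\subsection{Covariant operators}
Write $|n|=|n_1|+|n_2|$ for $n\in\Z^2$ and $|t|=\max(|t_1|,|t_2|)$ for $t\in\R^2$. Let $\cA_r$ consist of the families $A=(A_n)_{n\in\Z^2}$ of bounded operators between two Hilbert spaces with $\|A\|_r=\sum e^{r|n|}\|A_n\|<\infty$. When both spaces are $\C^M$ we write $\cA_r(\C^M)$. Such a family acts on $\ell^2$ sequences by
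\[
(A_\theta u)(j)=\sum_nA_ne^{2\pi in_2(\theta+j\alpha)}u(j+n_1),
\]
so that
\begin{equation}\label{prod}
(AA')_n=\sum_{p+p'=n}e^{2\pi i\alpha p_1p_2'}A_pA'_{p'},\qquad (A^*)_n=e^{2\pi i\alpha n_1n_2}A_{-n}^*.
\end{equation}
Positivity and invertibility refer to the norm $\|A\|=\sup_\theta\|A_\theta\|$. We use \eqref{prod} also for formal series, whenever the sums converge absolutely. The trace is
\[
\tau(A)=\tr A_{(0,0)}=\int_\T\tr A_\theta(0,0)\,d\theta .
\]

Set $A^t_n=e^{\langle t,n\rangle}A_n$. This respects products, and $(A^*)^t=(A^{-t})^*$. If $X$ denotes multiplication by $j$, then $A^t_\theta=e^{-t_1X}A_{\theta+t_2/2\pi i}\,e^{t_1X}$.

We recall the Combes--Thomas estimate \cite{CT}. If $A\in\cA_r$ and $\|A^{-1}\|\le\kappa$ with $\kappa\ge1$, then
\begin{equation}\label{CT}
\|(A^{-1})_n\|\le2\kappa e^{-c|n|/\kappa},\qquad c=c(r,\|A\|_r)>0 .
\end{equation}
Indeed, $(A^t)^{-1}$ is holomorphic and bounded by $2\kappa$ for complex $t$ with $|\re t|\le c/\kappa$, and it equals $(A^{-1})^t$ for imaginary $t$.

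\subsection{The determinant}
For $b\in\cA_0(\C^M)$ put
\[
L(b)=\inf_{\varepsilon>0}\tfrac12\tau\log(b^*b+\varepsilon),
\]
as in \cite{FK}. This function is upper semicontinuous. At invertible $b$ it is smooth, with $dL=\re\tau(b^{-1}db)$. The operators $b^*b$ and $bb^*$ have the same moments and $\tau$ is faithful. Hence $L(b^*)=L(b)$, and $b$ is invertible as soon as it is bounded below.

For an interval $J\subset\Z$, let $\mathcal D_J(b,\theta)$ be the norm of the exterior product of the $M|J|$ columns of $b_\theta$ indexed by $J$. Let $\mathcal D_J'(b,\theta)$ be the same quantity with any one column omitted.

\begin{lemma}\label{det}
Let $b\in\cA_r(\C^M)$ with $r>0$.
\begin{enumerate}
\item $\limsup_{|J|\to\infty}\sup_\theta|J|^{-1}\log\mathcal D_J(b,\theta)\le L(b)$, and likewise for $\mathcal D_J'$.
\item $|J|^{-1}\int\log\mathcal D_J(b,\theta)\,d\theta\ge L(b)$.
\item $L(b^t)$ is convex in $t$, and $L$ is subharmonic or $\equiv-\infty$ along holomorphic families.
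\item If $b$ is invertible, then $m(b):=\tau(b^{-1}\partial b)\in\Z^2$, where $(\partial b)_n=nb_n$. Thus $\nabla_tL(b^t)=m(b^t)$ wherever $b^t$ is invertible.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $d_{J,\varepsilon}(\theta)$ be the determinant of the restriction of $b_\theta^*b_\theta+\varepsilon$ to $J$. Polynomial approximation of the logarithm and unique ergodicity give Szeg\H o's limit $|J|^{-1}\log d_{J,\varepsilon}\to\tau\log(b^*b+\varepsilon)$, uniformly in $\theta$. Since $\mathcal D_J^2\le d_{J,\varepsilon}$ and $(\mathcal D'_J)^2\le\varepsilon^{-1}d_{J,\varepsilon}$, we get (1).

By Fischer's inequality, $\int\log d_{J,\varepsilon}$ is subadditive in $J$, so its normalized limit is an infimum. Letting $\varepsilon\to0$ gives (2). It also shows that the averages in (2) decrease to $L(b)$ along $|J|=2^k$. These averages are plurisubharmonic in holomorphic parameters. For $b^t$ with complex $t$, they do not depend on $\im t$. This gives (3).

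For (4), keep the coefficients of $b$ fixed and replace $\alpha$ in \eqref{prod} by a nearby $p/q$. By \eqref{CT} and a Neumann series in $\cA_0$, the element $b$ stays invertible and $m(b)$ changes by an arbitrarily small amount. At $p/q$, the components of $q\,m(b)$ are the winding numbers, in the two Bloch variables, of the determinant of the $Mq\times Mq$ Floquet matrix. That determinant is unchanged when either variable is multiplied by a $q$-th root of unity. So both winding numbers are divisible by $q$.
\end{proof}

\subsection{Boundary values}
Let $I$ be a bounded open interval, $D$ the disc with diameter $I$, and $D_+=D\cap\{\im E>0\}$. If $F$ is holomorphic and of polynomial growth in $1/\im E$ on $D_+$, then for $\varphi\in C_c^\infty(I)$ the limit
\[
\langle F\rangle_\varphi=\lim_{\delta\downarrow0}\int\varphi(E)F(E+i\delta)\,dE
\]
exists. For each $p\ge0$ it satisfies
\begin{equation}\label{bv}
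|\langle F\rangle_\varphi|\le C_{\varphi,p}\sup_{D_+}(\im E)^p|F(E)|,
\end{equation}
and the same bound holds for the integrals with small $\delta$. If $\langle F\rangle_\varphi$ is real for all real $\varphi$, then $F$ extends holomorphically to $D$ by Schwarz reflection. See \cite[\S3.1]{Ho}.

\section{Reduction to finite matrices}

Let $\cK=L^2((0,1)\times\Omega)$ and identify $L^2(\cM)$ with $\ell^2(\Z;\cK)$. For $r\le\rho$, multiplication by $V\in X_\rho$ is then an element of $\cA_r$, with coefficient $V_k(x,y)e^{2\pi ik\alpha x}$ at $n=(0,k)$.

Consider $-\Delta$ on $(0,1)\times\Omega$, with Neumann conditions at $x=0,1$ and Dirichlet conditions on $\partial\Omega$. For $\Lambda\in\N$, let $B:\C^M\to\cK$ be $\sqrt\Lambda$ times an isometry onto its spectral subspace for $[0,\Lambda]$. We let $B$ act in every cell. Neumann bracketing gives $-\Delta+BB^*\ge\Lambda$. Put
\[
R=(H+BB^*-E)^{-1},\qquad a=a(E,V)=1-B^*RB .
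\]
For $0<r\le\rho$, let $\cO_{\Lambda,r}$ be the set of $(E,V)\in\C\times X_\rho$ for which $R$ exists and belongs to $\cA_r$. By Neumann series, this set is open and $R$ is analytic on it. We have $a(\bar E,V)=a(E,V)^*$.

\begin{lemma}\label{gru}
\begin{enumerate}
\item Every $(E,V)\in\R\times X_\rho$ lies in some $\cO_{\Lambda,r}$ with $r\in\Q$.
\item If $(E,V)\in\cO_{\Lambda,r}$ and $G=(H-E)^{-1}$ exists, then
\[
a^{-1}=1+B^*GB,\qquad G=R+GBB^*R=R+RBa^{-1}B^*R .
\]
\item Let $(E,V)\in\cO_{\Lambda,r}$ with $\im E>0$, and let $Y\in\cA_r(\C^M)$ satisfy $\im Y\le0$ and $\|Y\|\le\frac14$. Then $\|(a+Y)^{-1}\|\le 4+4\Lambda/\im E$. Moreover $m(a)=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (1), take $\Lambda\ge|E|+\|V\|_\infty+2$. For small $\eta$ and small $\im\theta$, the form of $e^{-\eta x}(H_{V,\theta}+BB^*-E)e^{\eta x}$ has real part at least $1$. Its inverse is therefore bounded and holomorphic in $\theta$, so the coefficients of $R$ decay exponentially. Part (2) is the resolvent identity.

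For (3), note that $\im a=-(\im E)B^*R^*RB$. Let $\xi$ be a unit vector with $\|(a+Y)\xi\|\le\frac14$. Then $\|B^*RB\xi\|\ge\frac12$, and hence
\[
\|(a+Y)\xi\|\ge(\im E)\|RB\xi\|^2\ge\im E/4\Lambda .
\]
Finally, $a-is$ is invertible for all $s\ge0$, and the integer vector $m(a-is)$ tends to $0$ as $s\to\infty$.
\end{proof}

\begin{definition}\label{flat}
Let $0<|t|<r/2$. We say that $V$ is \textbf{flat} for $(\Lambda,r,t,I)$ if the following conditions hold:
\begin{enumerate}
\item $\overline D\times\{V\}\subset\cO_{\Lambda,r}$, and $a(E,V)^t$ is invertible for $E\in\overline D$;
\item the constant $m=m(a(E,V)^t)$ is not zero;
\item $L(a(E,V))=L(a(E,V)^t)-\langle t,m\rangle$ for all $E\in I$.
\end{enumerate}
\end{definition}

Theorem~\ref{main} follows from three propositions. Let $X^U_\rho$ denote the set of elements of $X_\rho$ supported in $\T^2\times U$.

\begin{proposition}\label{p1}
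If $\Sigma(V)$ contains an interval, then $V$ is flat for some $(\Lambda,r,t,I)$ in which $r$, $t$ and the endpoints of $I$ are rational.
\end{proposition}

\begin{proposition}\label{p2}
Let $S\subset X_\rho$ be the set of potentials that are flat for given $(\Lambda,r,t,I)$. For each $V_0\in S$ there are $W\in X_\rho^U$ and a real $C^1$ function $\Phi$, defined near $V_0$, such that $\Phi$ vanishes on $S$ and $\partial_W\Phi(V_0)\neq0$.
\end{proposition}

\begin{proposition}\label{p3}
Let $D$ be a disc centred on $\R$. Let $S$ be the set of $V$ such that $\overline D\times\{V\}\subset\cO_{\Lambda,r}$ and $\Sigma(V)\cap\overline D$ is a single point of $D$. Then $S$ satisfies the conclusion of Proposition~\ref{p2}.
\end{proposition}

\subsection{Proof of Theorem \ref{main} and Corollary \ref{cor}}
By Lemma~\ref{gru}(1) and Proposition~\ref{p1}, the potentials whose spectrum is not a Cantor set are covered by countably many sets $S$ of the two kinds above. Fix such an $S$ and a point $V_0\in S\cap(V_*+\cX)$.

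The continuous functional $d\Phi(V_0)$ does not vanish on the closure of $\cX$, so $\partial_{W'}\Phi(V_0)\ne0$ for some $W'\in\cX$. On a small closed ball of $V_*+\cX$ about $V_0$, the function $\Phi$ is strictly monotone along lines parallel to $W'$. Its zero set in that ball is closed and meets each such line at most once. Since $\cX$ is separable, countably many of these balls cover $S\cap(V_*+\cX)$. This proves the theorem.

For Corollary~\ref{cor}(1), take $\rho<2\pi h$. Polynomials in $e^{\pm2\pi i\theta_1}$, $e^{\pm2\pi i\theta_2}$ and $y$ are dense in $X_\rho$, so the theorem applies with $U=\Omega$. For (2), the condition that a given closed interval is not contained in $\Sigma(V)$ is $C^0$-open. By (1) it is $C^k$-dense. Intersect over intervals with rational endpoints. \qed

\section{Invertibility after complex deformation}

\subsection{Proof of Theorem \ref{global}}
Write $\ell(t)=L(b^t)$. This function is convex, bounded above locally and finite at $0$. Hence it is finite and continuous for $|t|<r$. Let $J=[-n,n]$.

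\smallskip
\textbf{Step 1: Lower bounds uniform in the phase.}
Fix $t_1$ and put $z=\theta+t_2/2\pi i$. The functions
\[
u_n(z)=|J|^{-1}\log\mathcal D_J(b^t,\theta)
\]
are subharmonic in $z$ and locally uniformly bounded above. By Lemma~\ref{det}(1),(2), they converge to $\ell$ in $L^1_{\rm loc}$. In particular their Riesz measures $\mu_n$ have locally bounded mass.

Let $A_\delta$ denote the average over a disc of radius $\delta$. Jensen's formula gives
\[
u_n(z)\ge A_\delta u_n(z)-\int\log^+\frac{\delta}{|\im z-\im\zeta|}\,d\mu_n(\zeta).
\]
The first term converges locally uniformly to $A_\delta\ell\ge\ell$. The second term depends only on $t_2$, and its integral over a compact range of $t_2$ is $O(\delta)$, uniformly in $n$. As $\delta$ is arbitrary, $(\ell-\inf_\theta u_n)^+\to0$ locally in measure.

By Fubini's theorem, almost every $t$ therefore has two properties: $\ell$ is differentiable at $t$, and along a subsequence
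\begin{equation}\label{low}
\inf_\theta\mathcal D_J(b^t,\theta)\ge e^{|J|(\ell(t)-o(1))}.
\end{equation}

\smallskip
\textbf{Step 2: A left parametrix.}
Fix such a $t$, and write $t\pm s$ for $(t_1\pm s,t_2)$. Choose $s>0$ so small that $|t|+s<r$ and
\[
\ell(t+s)+\ell(t-s)-2\ell(t)\le s/8 .
\]
Let $\Xi$ be the exterior product of the columns of $b^t_\theta$ indexed by $J$, and choose one of the $M$ columns at site $0$. For $\xi\in\ell^2$, let $\Xi[\xi]$ be the product with that column replaced by $\xi$. The functional
\[
\lambda(\xi)=\langle\Xi,\Xi[\xi]\rangle/\|\Xi\|^2
\]
equals $1$ on the chosen column and $0$ on the other columns indexed by $J$.

Let $\xi$ be a standard basis vector at site $j$. Apply the exterior power of $e^{\pm sX}$ to the first factor of the inner product, and that of $e^{\mp sX}$ to the second. The Cauchy--Schwarz inequality gives
\[
|\lambda(\xi)|\le e^{\mp sj}\,\frac{\mathcal D_J(b^{t\mp s},\theta)\,\mathcal D'_J(b^{t\pm s},\theta)}{\mathcal D_J(b^t,\theta)^2}.
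\]
By Lemma~\ref{det}(1) and \eqref{low}, we get $|\lambda(\xi)|\le e^{sn/2-s|j|}$ for all $\theta$, when $n$ is large in the subsequence. Consequently $\lambda$ is at most $Ce^{sn/2-s|j|}$ on the columns at a site $j\notin J$.

These functionals and their covariant translates form the rows of an operator $K_\theta$, bounded uniformly in $\theta$. By Schur's test, $\|K_\theta b^t_\theta-1\|\le Ce^{-sn/2}<\frac12$. So $b^t$ is bounded below, hence invertible. The set of such $t$ is clearly open.

\smallskip
\textbf{Step 3: Slopes.}
On this dense set $\nabla\ell\in\Z^2$, and $\nabla\ell$ is locally bounded. A convex function has at most one supporting plane with a given slope. Thus $\ell$ agrees locally with a maximum of finitely many affine functions on a dense set, and hence everywhere. \qed

\subsection{Proof of Proposition \ref{p1}}
Shrink the given interval to an open interval $I_0\subset\Sigma(V)$ with $I_0\times\{V\}\subset\cO_{\Lambda,r}$, and write $a(E)=a(E,V)$. The subharmonic function $L(a(E))$ is finite off the real axis. Hence it is finite at almost every $E\in I_0$. By Theorem~\ref{global}, the open set
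\[
O=\{E\in I_0:\ a(E)^t\text{ is invertible for some }|t|<r\}
\]
is not empty. For $E\in O$ the convex function $t\mapsto L(a(E)^t)$ is finite.

Let $E'\to E\in O$. Then $L(a(E')^t)\to L(a(E)^t)$ on the dense set of $t$ at which $a(E)^t$ is invertible. By convexity the convergence holds at every $t$. So $L(a(E))$ is continuous on $O$.

By Theorem~\ref{global}, for each $E\in O$ there is a rational $t$ with $0<|t|<r/2$ such that $a(E)^t$ is invertible and the supporting plane at $t$ passes through $(0,L(a(E)))$. For fixed $t$, the set of such $E$ is an $F_\sigma$. Baire's theorem gives $t$ and $I$ satisfying conditions (1) and (3) of Definition~\ref{flat}.

It remains to exclude $m=0$. Suppose $m=0$. Since $a(E)^{-t}=(a(\bar E)^t)^*$, the slope at $-t$ vanishes too. For $b$ close to $a(E)$ with $E\in D$, the convex function $s\mapsto L(b^{st})$ then has zero derivative at $s=\pm1$. Hence $L(b)=L(b^t)$. Differentiating in the directions $1$ and $i$ at non-real $E$ gives
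\[
\tau(a(E)^{-1})=\tau\big((a(E)^t)^{-1}\big).
\]
By Lemma~\ref{gru}(2), $\tau(B^*GB)$ is thus holomorphic across $I$. This function is the Borel transform of the averaged spectral measure of the columns of $B$. So $1_I(H_{V,\theta})B=0$ for almost every $\theta$. For such $\theta$, the operator $G=R+GBB^*R$ stays bounded as $E$ approaches a point of $I$. This contradicts $I\subset\Sigma(V)$. \qed

\section{The first variation}

In this section $V$ is flat for $(\Lambda,r,t,I)$. We use three inverses of $a(E)$, regarded as formal series:
\[
g^{\pm t}(E)=\big((a(E)^{\pm t})^{-1}\big)^{\mp t}\quad(E\in D),\qquad g^0(E)=a(E)^{-1}\quad(E\in D_+).
\]
By \eqref{CT} and Lemma~\ref{gru}(3),
\begin{equation}\label{gb}
\|g^{\pm t}_n\|\le Ce^{\mp\langle t,n\rangle-c|n|},\qquad \|g^0_n\|\le C(\im E)^{-1}e^{-c|n|\im E}.
\end{equation}
For real $E$ we have $(g^t)^*=g^{-t}$. On $D_+$ define
\[
\Pi^\pm=\frac{g^0-g^{\pm t}}{2\pi i}.
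\]

\begin{lemma}\label{first}
The coefficients of $\Pi^\pm$ extend holomorphically to $D$, and $\|\Pi^\pm_n\|\le Ce^{|t||n|}$ on compact subsets of $D$. For $E\in I$:
\begin{enumerate}
\item $\Pi^\pm$ is self-adjoint, and $\tau(\Pi^\pm Y)\ge0$ for every $Y\ge0$ in $\cA_r(\C^M)$;
\item $a\Pi^\pm=\Pi^\pm a=0$;
\item $\Pi^\pm\neq0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Since $a(E)$ is self-adjoint on $I$, the potential is also flat for $-t$, with slope $-m$. So it suffices to treat $\Pi^+$.

For $b$ near $a(\overline D)$, put $\Psi(b)=L(b)-L(b^t)+\langle t,m\rangle$. By convexity, $\Psi\ge0$. Let $\varphi\in C_c^\infty(I)$ be non-negative, and let $Y\in\cA_r(\C^M)$ satisfy $\im Y\le0$. For small $\sigma\ge0$, let $F_\sigma(E)$ be the function $\tau((g^0-g^t)Y)$ computed with $a+\sigma Y$ in place of $a$. By Lemma~\ref{gru}(3),
\[
|F_\sigma|\le C(\im E)^{-1},\qquad |\partial_\sigma F_\sigma|\le C(\im E)^{-2}.
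\]
For small $s,\delta>0$ we have
\begin{align*}
0&\le\int\varphi(E)\,\Psi(a(E+i\delta)+sY)\,dE\\
&=\int\varphi(E)\,\Psi(a(E+i\delta))\,dE+\int_0^s\re\int\varphi(E) F_\sigma(E+i\delta)\,dE\,d\sigma .
\end{align*}
As $\delta\to0$, the first term on the right tends to $0$, by flatness, upper semicontinuity and Fatou's lemma. Now divide by $s$ and let $s\to0$. Using \eqref{bv}, we obtain
\begin{equation}\label{var}
\re\big\langle2\pi i\,\tau(\Pi^+Y)\big\rangle_\varphi\ge0 .
\end{equation}

If $Y$ is self-adjoint, \eqref{var} applies to both $Y$ and $-Y$. Hence $\tau(\Pi^+Y)$ has real boundary values and extends to $D$. So $\Pi^+$ extends coefficientwise, with $\Pi^+(\bar E)=\Pi^+(E)^*$. Taking $-iY$ with $Y\ge0$ in \eqref{var} gives the positivity in (1).

By \eqref{gb} and reflection, $\|\Pi^+_n(E)\|\le C|\im E|^{-1}e^{|t||n|}$ on $D\setminus\R$. Let $[E_1,E_2]$ be the diameter of a slightly smaller disc, and apply the maximum principle there to $(E-E_1)(E-E_2)\Pi_n^+(E)$. This removes the factor $|\im E|^{-1}$ on compact subsets.

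Products of $\Pi^+$ with elements of $\cA_r$ therefore converge locally uniformly in $D$. On $D_+$ we have $a\Pi^+=\Pi^+a=0$, and by Lemma~\ref{gru}(3)
\[
2\pi i\,\tau(\Pi^+\partial a)=m(a)-m(a^t)=-m\ne0 .
\]
These identities persist on $I$, which gives (2) and (3).
\end{proof}

We now return to the waveguide. Define
\[
\Gamma^{\bullet}=RB\,g^{\bullet}B^*R\quad(\bullet=0,\pm t),\qquad P^\pm=RB\,\Pi^\pm B^*R .
\]
The coefficients of these series are trace class operators on $\cK$. Those of $\Gamma^\bullet$ satisfy \eqref{gb} in the trace norm. Let $\cM_\ell=(-\ell,\ell+1)\times\Omega$ for $\ell\in\N$.

\begin{lemma}\label{meas}
Let $E\in I$, $P=P^\pm(E)$ and $\ell\in\N$. The formal series
\[
P_\theta(j,j')=\sum_\nu P_{(j'-j,\nu)}e^{2\pi i\nu(\theta+j\alpha)},\qquad |j|,|j'|\le\ell,
\]
is the Fourier series of a finite positive operator-valued measure
\begin{equation}\label{dis}
\sum_i|\psi_{i,\theta}\rangle\langle\psi_{i,\theta}|\,\mu(d\theta)
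\end{equation}
on $\T$. Here $\psi_{i,\theta}\in L^2(\cM_\ell)$ solves $(H_{V,\theta}-E)\psi=0$ in the interior of $\cM_\ell$. Moreover, $\tr(1_\omega P_{(0,0)})>0$ for every non-empty open $\omega\subset(0,1)\times\Omega$.
\end{lemma}

\begin{proof}
Let $u(\theta)$ be a trigonometric polynomial with values in $L^2(\cM_\ell)$. Let $Z$ be the covariant operator from $\ell^2(\Z)$ to $L^2(\cM)$ whose column at $0$ is $u(\theta)$. By Lemma~\ref{first}(1),
\[
\int\langle u,P_\theta u\rangle\,d\theta=\tau(Z^*PZ)=\tau\big(\Pi^\pm(B^*RZ)(B^*RZ)^*\big)\ge0 .
\]
By Herglotz's theorem, $P_\theta$ is a positive operator-valued measure. Its total mass is of trace class. Let $\mu$ be its trace and $K(\theta)$ its density with respect to $\mu$. Diagonalizing $K(\theta)$ gives \eqref{dis}.

For $\zeta\in C_c^\infty(\cM_\ell)$ we have $B^*R(H-E)\zeta=aB^*\zeta$. Since $\Pi^\pm a=0$, it follows that $K(\theta)(H_{V,\theta}-E)\zeta=0$ for $\mu$-almost every $\theta$. Using a countable dense set of $\zeta$, we see that the $\psi_{i,\theta}$ are solutions.

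Suppose that $\tr(1_\omega P_{(0,0)})=0$. Then almost all $\psi_{i,\theta}$ vanish on $\omega$. By unique continuation for $\Delta$ plus a bounded potential \cite[\S17.2]{Ho}, they vanish on $\cM_\ell$. As $\ell$ is arbitrary, $P=0$. But then $\Pi^\pm=(1-a)\Pi^\pm(1-a)=B^*PB=0$, contrary to Lemma~\ref{first}(3).
\end{proof}

\section{The second variation}

Fix a flat potential $V_0$ and a non-negative, non-zero $\varphi\in C_c^\infty(I)$. Fix also a ball $\omega$ compactly contained in $(0,1)\times U$. Unless stated otherwise, all objects are evaluated at $V_0$.

\subsection{The overlap function}
For a series $A$, abbreviate $A_{(0,\nu)}$ to $A_{[\nu]}$. Let $\beta$ be a bounded bilinear form on the trace class of $\cK$, and set
\[
c_\beta(s)=\sum_{\nu\in\Z}e^{2\pi i\nu s}\int\varphi(E)\Big(\beta\big(P^+_{[\nu]},P^-_{[-\nu]}\big)+\beta\big(P^-_{[\nu]},P^+_{[-\nu]}\big)\Big)\,dE .
\]
The measures $P_\theta^\pm$ may be singular, so the convergence of this series needs proof.

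By Lemma~\ref{first}, the coefficients of $\Gamma^0$ continue holomorphically across $I$. Denote their values on $I$ by $\Gamma^{\uparrow}$, and put $\Gamma^\downarrow=(\Gamma^\uparrow)^*$. Write $\beta_\nu(A)=\beta(A_{[\nu]},A_{[-\nu]})$.

\begin{lemma}\label{overlap}
The series $c_\beta$ converges absolutely. Its $\nu$-th coefficient equals
\begin{equation}\label{coef}
\frac1{4\pi^2}\int\varphi\,\Big(\beta_\nu(\Gamma^t)+\beta_\nu(\Gamma^{-t})-\beta_\nu(\Gamma^\uparrow)-\beta_\nu(\Gamma^\downarrow)\Big)\,dE .
\end{equation}
\end{lemma}

\begin{proof}
On $I$ we have $\Gamma^{\pm t}=\Gamma^\uparrow-2\pi iP^\pm$. Take the adjoint of the identity for $\Gamma^t$, using that $P^+$ is self-adjoint and $(\Gamma^t)^*=\Gamma^{-t}$. This gives
\[
\Gamma^\downarrow=\Gamma^\uparrow-2\pi i(P^++P^-).
\]
Expanding the four terms proves \eqref{coef}.

By \eqref{gb}, $\beta_\nu(\Gamma^{\pm t})$ decays exponentially in $\nu$, because the factors $e^{\pm t_2\nu}$ cancel. Also by \eqref{gb}, for $n\neq0$,
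\[
|\beta(\Gamma^0_n,\Gamma^0_{-n})|\le C(\im E)^{-2}e^{-c|n|\im E}\le C(\im E)^{-5}|n|^{-3}.
\]
Hence \eqref{bv} gives
\begin{equation}\label{dec}
\big|\big\langle\beta(\Gamma^0_n,\Gamma^0_{-n})\big\rangle_\varphi\big|\le C|n|^{-3}.
\end{equation}
This bounds the term with $\Gamma^\uparrow$. The term with $\Gamma^\downarrow$ is bounded in the same way after complex conjugation.
\end{proof}

For real $w\in C_c(\omega)$, let $\beta^w(p,p')=\tr(pwp'w)$.

\begin{lemma}\label{nonzero}
There is a real $w\in C_c(\omega)$ with $c_{\beta^w}(0)\neq0$.
\end{lemma}

\begin{proof}
Let $(w_i)$ be a dense sequence in the real space $C_c(\omega)$. Fix $j\in\Z$ and $\ell\ge|j|+1$, and let $\omega_j$ be the translate of $\omega$ by $j$ in the $x$-direction.

\smallskip
\textbf{Step 1: An inequality for pairs of solutions.}
For every $\varepsilon>0$ there is $C\in\N$ such that
\begin{equation}\label{ucp}
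\|\psi\|^2_{L^2(\omega_j)}\|\psi'\|^2_{L^2(\omega)}\le\varepsilon\|\psi\|^2_{L^2(\cM_\ell)}\|\psi'\|^2_{L^2(\cM_\ell)}+C\sum_{i\le C}|\langle\psi,w_i\psi'\rangle|^2
\end{equation}
whenever $E\in\overline I$ and $\psi,\psi'$ solve the equation in $\cM_\ell$ at arbitrary phases $\theta,\theta'$.

Indeed, otherwise there are normalized pairs violating \eqref{ucp} with $C\to\infty$. By interior elliptic estimates, a subsequence converges locally uniformly to a pair of solutions. The limits satisfy $\psi\not\equiv0$, $\psi'\not\equiv0$ on $\omega$, and $\bar\psi\psi'=0$ on $\omega$. So $\psi$ vanishes on an open set, contrary to unique continuation.

\smallskip
\textbf{Step 2: Integration.}
Let $\beta^\omega(p,p')=\tr(1_\omega p)\tr(1_\omega p')$ and $\beta^1(p,p')=\tr p\,\tr p'$. Let $\mathcal F_K\ge0$ be the Fej\'er kernel. For each $E\in I$, integrate \eqref{ucp} against $\mathcal F_K(\theta-\theta')$, taking $\psi$ from the decomposition \eqref{dis} of $P^+$ and $\psi'$ from that of $P^-$. Add the same inequality with $P^+$ and $P^-$ exchanged, and integrate against $\varphi(E)\,dE$.

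Since $P^\pm_\theta(j,j)=P^\pm_{\theta+j\alpha}(0,0)$, each resulting term is a Fej\'er mean of some $c_\beta$, evaluated at a multiple of $\alpha$. Letting $K\to\infty$ and using Lemma~\ref{overlap}, we get
\[
0\le c_{\beta^\omega}(j\alpha)\le\varepsilon\sum_{|i|,|i'|\le\ell}c_{\beta^1}((i-i')\alpha)+C\sum_{i\le C}c_{\beta^{w_i}}(0).
\]

\smallskip
\textbf{Step 3: Conclusion.}
Suppose that the lemma fails. The last sum is then zero, and $\varepsilon\to0$ gives $c_{\beta^\omega}(j\alpha)=0$ for every $j$. As $c_{\beta^\omega}$ is continuous and $\alpha$ is irrational, $c_{\beta^\omega}\equiv0$. But by Lemma~\ref{meas} its mean value is
\[
2\int\varphi\,\tr\big(1_\omega P^+_{(0,0)}\big)\tr\big(1_\omega P^-_{(0,0)}\big)\,dE>0 . \qedhere
\]
\end{proof}

\subsection{Averaging over harmonics}
For real $w\in C_c(\omega)$ and $k\in\Z$, define
\[
e_k(\theta_1,\theta_2,y)=w(\theta_1,y)\,e^{2\pi ik(\theta_2-\alpha\theta_1)},\qquad 0\le\theta_1<1 .
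\]
As a covariant operator, $e_k$ has the single coefficient $w$, at $n=(0,k)$. The real potentials
\[
W_k=e_k+e_{-k},\qquad W_k'=i(e_k-e_{-k})
\]
belong to $X_\rho^U$. Let $A$ be one of the series $\Gamma^0$, $\Gamma^t$, or any element of $\cA_0$ whose coefficients are summable in the trace norm. From \eqref{prod} we find
\begin{equation}\label{avg}
\tau(AW_kAW_k)+\tau(AW_k'AW_k')=4\sum_{n\in\Z^2}e^{2\pi i\alpha n_1(k-n_2)}\beta^w(A_n,A_{-n}).
\end{equation}
Averaging over $1\le k\le K$ and letting $K\to\infty$ leaves only the terms with $n_1=0$.

\subsection{Proof of Proposition \ref{p2}}
For $W\in X_\rho$, put $a_W=\partial_Wa=B^*RWRB$. For $V$ near $V_0$ define
\[
\Phi_W(V)=\re\big\langle\tau\big((g^0-g^t)\,a_W\big)\big\rangle_\varphi ,
\]
where $g^0$, $g^t$ and $a_W$ are evaluated at $V$. The derivatives of the function inside the brackets with respect to $V$ are bounded by powers of $1/\im E$. By \eqref{bv}, $\Phi_W$ is therefore smooth.

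If $V$ is flat, then $\tau(\Pi^+a_W)$ is holomorphic across $I$ by Lemma~\ref{first}. It is real on $I$, because $a_W$ is self-adjoint there. Hence $\Phi_W(V)=0$.

Now differentiate at $V_0$. The term containing $\partial_W^2a$ vanishes for the same reason. Since $\partial_Wg^\bullet=-g^\bullet a_Wg^\bullet$, cyclicity of the trace gives
\[
\partial_W\Phi_W(V_0)=\re\big\langle\tau(\Gamma^tW\Gamma^tW)-\tau(\Gamma^0W\Gamma^0W)\big\rangle_\varphi .
\]
Take $w$ from Lemma~\ref{nonzero} and apply \eqref{avg}. By \eqref{gb} and \eqref{dec}, we may interchange the sum over $n$ with both the bracket and the average over $k$. Moreover $\overline{\beta^w_\nu(A)}=\beta^w_\nu(A^*)$. Thus \eqref{coef} yields
\begin{align*}
&\lim_{K\to\infty}\frac1K\sum_{k=1}^K\Big(\partial_{W_k}\Phi_{W_k}(V_0)+\partial_{W_k'}\Phi_{W_k'}(V_0)\Big)\\
&\qquad=4\sum_\nu\re\int\varphi\,\big(\beta^w_\nu(\Gamma^t)-\beta^w_\nu(\Gamma^\uparrow)\big)\,dE=8\pi^2c_{\beta^w}(0)\neq0 .
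\end{align*}
So $\partial_W\Phi_W(V_0)\neq0$ for some $W$ among the $W_k$ and $W_k'$. Take $\Phi=\Phi_W$. \qed

\subsection{Proof of Proposition \ref{p3}}
Let $V_0\in S$, and let $E_0$ be the point of $\Sigma(V_0)$ in $D$. For $V$ near $V_0$, let $Q$ be the Riesz projection of $H_V$ for $D$, and let $T=(H_V-E_0)Q$. By Lemma~\ref{gru}(2), both are contour integrals over $\partial D$ involving only $RBa^{-1}B^*R$. By \eqref{CT}, their coefficients decay exponentially in the trace norm and depend smoothly on $V$.

The smooth function
\[
f(V)=\tau(Q)\,\tau(T^2)-\tau(T)^2
\]
is non-negative by the Cauchy--Schwarz inequality, and it vanishes on $S$. Hence $\partial_Wf$ vanishes on $S$ for every $W$. At $V_0$ we have $T=0$ and $\partial_WT=QWQ$, so
\[
\tfrac12\partial_W^2f(V_0)=\tau(Q)\,\tau(QWQW)-\tau(QW)^2 .
\]

Take a non-negative, non-zero $w\in C_c(\omega)$. Then $\tau(QW_k)$ and $\tau(QW_k')$ tend to $0$ as $k\to\infty$. By \eqref{avg}, the average over $k$ of $\tau(QW_kQW_k)+\tau(QW_k'QW_k')$ tends to
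\[
4\int_\T\tr\big(Q_\theta(0,0)\,w\,Q_\theta(0,0)\,w\big)\,d\theta .
\]
This number is positive. Otherwise all eigenfunctions in the range of $Q_\theta$ would vanish on the open set $\{w>0\}$, and unique continuation would give $Q=0$. Therefore $\partial_W^2f(V_0)\ne0$ for some $W$ among the $W_k$ and $W_k'$. Take $\Phi=\partial_Wf$. \qed

\end{document}
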